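\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.25in]{geometry}
\DeclareMathOperator\forb{forb}
\DeclareMathOperator\fs{fs}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\Var{Var}
\newcommand\E{\mathbb{E}}
\newcommand\cT{\mathcal{T}}
\newcommand\cS{\mathcal{S}}
\newcommand\cP{\mathcal{P}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\eps{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\begin{document}
\title{A proof of the forbidden submatrix conjecture\\ of Anstee, Frankl, F\"uredi and Pach}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\fs(m,F)$ be the largest number of distinct columns in an $m$-rowed $(0,1)$-matrix that does not contain $F$ as a submatrix, where the order of the rows and of the columns matters. Anstee and F\"uredi, and Frankl, F\"uredi and Pach, conjectured in the 1980s that $\fs(m,F)=O(m^k)$ for every $k$-rowed $F$. The best general bounds in the literature are $m^{2+o(1)}$ for $k=2$ and $m^{5k/3-1+o(1)}$ for $k\geq3$. We prove the conjecture for every $k$. For matrices with entries in $\{0,1,\ldots,r-1\}$ we deduce the bound $O(m^k(r-1)^m)$, which is best possible. By a separate argument we obtain an explicit bound that is weaker by a factor of order $\log m$ and allows $F$ to use all $r$ symbols.
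\end{abstract}

\section{Introduction}
An \emph{$r$-matrix} has all its entries in $\{0,1,\ldots,r-1\}$. We write $|A|$ for the number of columns of a matrix $A$, and call $A$ \emph{simple} if no column is repeated. A \emph{submatrix} of $A$ is obtained by deleting rows and columns, keeping the order of those that remain. We study
\[
\fs(m,r,F)=\max\{|A|\colon A\text{ is a simple $m$-rowed $r$-matrix with no submatrix }F\}.
\]
Forbidding every row and column permutation of $F$ gives the smaller forbidden configuration number $\forb(m,r,F)$. In both functions $r$ is omitted when $r=2$.

A set of columns of an $r$-matrix \emph{shatters} a set $S$ of rows if all $r^{|S|}$ possible patterns occur on $S$. Both problems go back to the following theorem of Sauer, of Perles and Shelah, and of Vapnik and Chervonenkis.

\begin{thm}[\cite{Sauer,Shelah,VC}]\label{sauer}
A simple $m$-rowed $(0,1)$-matrix that shatters no set of $k$ rows has at most $\binom{m}{\leq k-1}=\sum_{i<k}\binom mi$ columns.
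\end{thm}

For configurations, it is classical that $\forb(m,F)=O(m^k)$ whenever $F$ has $k$ rows; see the survey \cite{survey}. Alon \cite{Alon} extended Theorem \ref{sauer} to larger alphabets. For $r\geq3$ and $(0,1)$-matrices $F$, the exponential function $\forb(m,r,F)$ was studied by Dillon and Sali \cite{DS} and by Peaslee, Sali and Yan \cite{PSY}. The latter paper describes an extremal matrix by a \emph{choice}, which lists the patterns missing from each small set of rows.

For submatrices a single choice no longer suffices, because the pattern missing from a set of $k$ rows may change a bounded number of times as the columns are read from left to right. The central conjecture on forbidden submatrices says that the exponent $k$ survives these changes.

\begin{conj}[Anstee and F\"uredi \cite{AF}; Frankl, F\"uredi and Pach \cite{FFP}]\label{conj}
For every $k$-rowed $(0,1)$-matrix $F$, we have $\fs(m,F)=O(m^k)$.
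\end{conj}

Frankl, F\"uredi and Pach \cite{FFP} proved the bound $O(m^{2k-1})$. For $F$ with $c$ columns, Anstee \cite{Anstee} lowered the exponent by $(k-1)/(13\log_2c)$. Anstee and Chen \cite{AC} verified the conjecture for some special matrices. The strongest general results are due to M\'eroueh \cite{Meroueh}, who obtained $m^{2+o(1)}$ for $k=2$ and $m^{5k/3-1+o(1)}$ for $k\geq3$.

Our main result settles the conjecture.

\begin{thm}\label{main}
For every $k\geq1$ and every $k$-rowed $(0,1)$-matrix $F$, there is a constant $C_F$ such that $\fs(m,F)\leq C_Fm^k$ for all $m\geq1$.
\end{thm}

Our second result transfers this bound to the multivalued setting of \cite{DS,PSY}, and records that it cannot be improved for any $k$ or $r$.

\begin{thm}\label{multi}
For every $r\geq2$ and every $k$-rowed $(0,1)$-matrix $F$, we have $\fs(m,r,F)=O(m^k(r-1)^m)$. If some non-zero column of $F$ lies between two zero columns, then $\fs(m,r,F)=\Theta(m^k(r-1)^m)$.
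\end{thm}

The proof of Theorem \ref{main} uses a limiting argument and gives no value for $C_F$. Our third result loses a logarithmic factor, but it is explicit and applies to every $r$-matrix $F$.

\begin{thm}\label{explicit}
Let $r\geq2$, let $F$ be a $k\times c$ $r$-matrix, and let $m\geq k$. Put $u=(r-1)^{m-k}$ and $D=\sum_{i<k}\binom mi(r-1)^{m-i}$. Then
\[
\fs(m,r,F)\leq D+2(c-1)\binom mk u\left(1+2k\left\lceil\log_2(D/u)\right\rceil\right).
\]
\end{thm}

Section \ref{prelim} sets up our two main tools. \emph{Cuts} record where missing patterns change, and \emph{cubes} are shattered sets of rows together with fixed entries in other rows.

Section \ref{proofmain} proves Theorem \ref{main}. From a supposed sequence of counterexamples we extract many cubes, most of which have, in every direction, many nearby cubes that use the same rows except one. Moving to a suitable neighbour changes the entry in one row of a cube and leaves its other rows alone. By chaining such moves we shatter the rows of a cube inside an interval of columns where this is impossible. The repeated passage to homogeneous subfamilies is in the spirit of F\"uredi's delta-system method \cite{Furedi}, although here the column sums are unbounded.

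Section \ref{multisection} proves Theorems \ref{multi} and \ref{explicit}, and Section \ref{closing} collects some questions.

\section{Preliminaries}\label{prelim}
\subsection{Cuts}
This subsection replaces the forbidden submatrix by a bound on the number of intervals that shatter a set of rows. Counting such intervals is the approach of \cite{FFP,AC,Meroueh}.

We identify the columns of a simple matrix $A$ with their positions, so that they are linearly ordered. A \emph{cut} is a place between two consecutive columns, and an interval \emph{contains} the cut if it contains both of them. A set of cuts divides the columns into intervals called \emph{segments}. Non-empty intervals $I_1,I_2,\ldots$ are \emph{successive} if $\max I_q\leq\min I_{q+1}$ for all $q$. Each cut is then contained in at most one of them.

\begin{definition}
Let $X$ be a set of columns and $S$ a set of rows. Let $\kappa(X,S)$ be the largest number of successive intervals $I$ such that $X\cap I$ shatters $S$. Let $\kappa^+(X,S)$ be the largest number of successive intervals $I$ such that $X\cap I$ shatters $S\cup\{v\}$ for some row $v\notin S$, which may depend on $I$. We call $A$ \emph{$(k,\ell)$-tame} if $\kappa(A,S)\leq\ell$ for every set $S$ of $k$ rows.
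\end{definition}

A one-column interval may be repeated, so $\kappa(X,\emptyset)=\infty$ when $X\neq\emptyset$.

\begin{lemma}\label{cuts}
If $S\neq\emptyset$, then $\kappa(X,S)$ is the least number of cuts such that $X\cap G$ shatters $S$ for no segment $G$. For every $S$, $\kappa^+(X,S)$ is the least number of cuts such that $X\cap G$ shatters $S\cup\{v\}$ for no segment $G$ and no $v\notin S$.
\end{lemma}
\begin{proof}
Each interval counted must contain a cut. Conversely, choose segments from left to right, each as long as possible. Adding the next column to every segment but the last gives successive intervals of the kind counted.
\end{proof}

\begin{lemma}\label{avoidtame}
A simple $r$-matrix that does not contain a given $k\times c$ $r$-matrix $F$ as a submatrix is $(k,2c-2)$-tame.
\end{lemma}
\begin{proof}
If $2c-1$ successive intervals shatter a $k$-set, then the $c$ odd-numbered ones are disjoint. We find $F$ by taking its $q$th column from the $q$th of these.
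\end{proof}

From here to the end of Section \ref{proofmain}, all matrices are $(0,1)$-matrices. By Lemma \ref{avoidtame}, Theorem \ref{main} follows from the next statement.

\begin{thm}\label{tame}
For all $k,\ell\geq1$, every simple $(k,\ell)$-tame matrix with $m$ rows has $O_{k,\ell}(m^k)$ columns.
\end{thm}

Tameness is preserved by deleting rows and columns, and by reversing the order of the columns. If a $(k,\ell)$-tame matrix shatters $t$ rows, then Lemma \ref{cuts} and Theorem \ref{sauer} give $2^t\leq(1+\ell\binom tk)\binom t{\leq k-1}$. Hence there is an integer $d=d(k,\ell)\geq1$ such that it shatters no set of more than $d$ rows.

\begin{lemma}\label{classes}
Let $A$ be a simple $(k,\ell)$-tame matrix with $m$ rows, and let $S,R$ be disjoint sets of rows with $|S|=k-1$. Partition the columns into classes $X$ according to their restrictions to $R$. Then
\[
\sum_{X\colon\kappa^+(X,S)>4\ell}\bigl(\kappa^+(X,S)+1\bigr)\leq2\ell m.
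\]
\end{lemma}
\begin{proof}
For any set $Y$ of columns, put $f(Y)=\max\{\kappa^+(Y,S)-2\ell,0\}$. Split $Y$ into $Y_0,Y_1$ according to the entry in a row $v\notin S$. We claim that $f(Y)\geq f(Y_0)+f(Y_1)$.

This follows from monotonicity if either term on the right is zero. Otherwise, take at most $\ell$ cuts such that no segment of $A$ shatters $S\cup\{v\}$. From optimal sequences of intervals for $Y_0$ and $Y_1$, discard the at most $2\ell$ intervals that contain a cut. No segment contains remaining intervals from both sequences, since $Y_0$ and $Y_1$ would both shatter $S$ there. So the remaining intervals, listed from left to right, are successive. This proves the claim.

Splitting by the rows of $R$ in turn gives $\sum_Xf(X)\leq\kappa^+(A,S)\leq\ell m$, where the last step uses Lemma \ref{cuts}. Finally, $\kappa^+(X,S)+1\leq2f(X)$ whenever $\kappa^+(X,S)>4\ell$.
\end{proof}

\subsection{Cubes}
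In this subsection, $A$ shatters no set of more than $d$ rows, and $V$ is a set of rows. We write $\tr(V)$ for the number of distinct restrictions of columns of $A$ to $V$. Distances are Hamming distances on $V$. A \emph{$p$-random} subset of $V$ contains each element independently with probability $p$.

\begin{thm}[Haussler, Littlestone and Warmuth \cite{HLW}]\label{hlw}
If $Z\subset\{0,1\}^V$ shatters no set of more than $d$ coordinates, then at most $d|Z|$ unordered pairs of elements of $Z$ are at distance $1$.
\end{thm}

\begin{definition}
A \emph{$j$-cube} on $V$ is a pair $x=(T,z)$, where $T\subset V$, $|T|=j$ and $z\in\{0,1\}^{V\setminus T}$, such that the columns agreeing with $z$ shatter $T$. Let $\cQ_j(V)$ be the set of $j$-cubes on $V$.

We write $T(x)=T$ and list its rows in increasing order as $v_1(x),\ldots,v_j(x)$. Put $S_i(x)=T(x)\setminus\{v_i(x)\}$. The \emph{position} $z_x\in\{0,1\}^V$ is obtained by extending $z$ by zeros. Distances to cubes are measured from their positions.
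\end{definition}

Every position is the restriction of a column. If $S_i(x)=S_i(x')$, then $v_{i'}(x)=v_{i'}(x')$ for all $i'\neq i$. Applying Theorem \ref{hlw} to $\{z\colon(T,z)\in\cQ_j(V)\}$ for each $T$ gives $|\cQ_{j+1}(V)|\leq d|\cQ_j(V)|$. Therefore
\begin{equation}\label{eq:cubes}
|\cQ_j(V)|\leq d^j\tr(V).
\end{equation}

The next lemma and its proof are adapted from Haussler's proof of his packing theorem \cite{Haussler}.

\begin{lemma}\label{cells}
Let $\cS$ be a non-empty set of cubes on $V$, let $w>0$, and let $R$ be a $p$-random subset of $V$. Partition $\cS$ according to the restrictions of the positions to $R$. We can choose a representative of each part so that the expected number of cubes at distance more than $w$ from their representative is at most $2d|\cS|/(pw)$.
\end{lemma}
\begin{proof}
Let $z$ be the position of a uniformly random member of $\cS$. For $U\subset V$, let $\mu$ be the distribution of $z|_U$. Then
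\[
\sum_{v\in U}\E\Var\bigl(z(v)\bigm|z|_{U\setminus\{v\}}\bigr)=\sum\frac{\mu(y)\mu(y')}{\mu(y)+\mu(y')}\leq\sum\min\{\mu(y),\mu(y')\}\leq d,
\]
where the last two sums are over pairs $\{y,y'\}$ at distance $1$ in the support of $\mu$. The final inequality follows by applying Theorem \ref{hlw} to $\{y\colon\mu(y)>t\}$ and integrating over $t>0$.

Take $U=R$ and average over $R$. The event $v\in R$ is independent of $R\setminus\{v\}$, so
\[
\sum_{v\in V}\E\Var\bigl(z(v)\bigm|z|_R\bigr)\leq\sum_{v\in V}\E\Var\bigl(z(v)\bigm|z|_{R\setminus\{v\}}\bigr)\leq d/p.
\]
Twice the left-hand side is the expected distance from $z$ to a uniformly random member of its part. In each part, choose a representative minimising the total distance to the other members, and apply Markov's inequality.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}
Suppose that Theorem \ref{tame} fails for some $k,\ell$. Then there is a sequence of simple $(k,\ell)$-tame matrices $A$, indexed by $\nu\in\mathbb N$, with $m$ rows and $n$ columns, such that $n/m^k\to\infty$. Restrict each matrix to a set $V$ of rows maximising $\tr(V)/\binom{|V|}{\leq k}$, and keep one copy of each column. We still have $n/m^k\to\infty$, so $m\to\infty$, and now
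\begin{equation}\label{eq:extremal}
\tr(U)\leq n\binom{|U|}{\leq k}\Big/\binom m{\leq k}\qquad\text{for every set $U$ of rows}.
\end{equation}

We use the following conventions. Objects depend on $\nu$, which we suppress, and a \emph{constant} does not depend on $\nu$. We fix a non-principal ultrafilter on $\mathbb N$. Limits are taken along it, and each assertion is made for all $\nu$ in some member of it.

A quantity is \emph{bounded} if it is at most a constant. If it depends on a cube, the same constant must work for all cubes in the family considered. A set $\cS$ is \emph{large} if $\lim|\cS|/n>0$, and \emph{negligible} otherwise. \emph{Almost all} means all but a negligible set. Thus sets of size $O(m^k)$ are negligible, and a large set split into a constant number of parts has a large part.

We also use \emph{diagonalisation}. If an assertion $\Phi(i)$ holds for every constant $i$, then $\Phi(i^*)$ holds for some $i^*\to\infty$. Indeed, take the largest $i^*\leq\nu$ for which it holds at index $\nu$.

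\subsection{A large family of cubes}
We first find cubes that have many close neighbours in each direction, while cubes with the same set of rows are far apart.

\begin{prop}\label{family}
There are a constant $e\geq k$, a set $V$ of rows, a large family $\cT\subset\cQ_e(V)$ and constants $w_1,w_2,\ldots$ with the following properties.
\begin{enumerate}[(a)]
\item For every constant $w$, distinct cubes $x,x'\in\cT$ at distance at most $w$ have $T(x)\neq T(x')$.
\item For each $j\in[e]$ there are partitions $\cP_j^1,\cP_j^2,\ldots$ of $\cT$, each coarser than the previous one. Cubes in the same class of $\cP_j^i$ have the same set $S_j$ and are at distance at most $w_i$. For every constant $i$, the partition $\cP_j^i$ has at most $n/i$ classes.
\end{enumerate}
\end{prop}
\begin{proof}
For $R\subset V$, the \emph{image} of a cube $(T,z)$ on $V$ is $(T,z|_{R\setminus T})$. Let $N_j(V,p)$ be the expected number of distinct images of $j$-cubes on $V$ when $R$ is $p$-random. This is a polynomial in $p$, non-decreasing on $[0,1]$. Define
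\[
\beta_j=\lim\max_V\frac{|\cQ_j(V)|}n,\qquad\lambda_j=\inf_{0<p<1}\lim\max_V\frac{N_j(V,p)}n,
\]
where the infimum is over constants $p$.

When $T\subset R$, the image of $(T,z)$ is a cube on $R$. This event is independent of $R\setminus T$. Hence (\ref{eq:cubes}) and (\ref{eq:extremal}) give, for constant $p$,
\[
p^jN_j(V,p)\leq\E|\cQ_j(R)|\leq d^j\,\E\tr(R)\leq d^j(p^k+o(1))n.
\]
So $\lambda_j=0$ for all $j<k$.

We claim that $\beta_j>0$ and $\lambda_j=0$ imply $\beta_{j+1}>0$. Choose $V$ and a constant $p_0>0$ with $N_j(V,1)-N_j(V,p_0)\geq\beta_jn/2$. At some $p\in[p_0,1]$ the derivative of $N_j(V,p)$ is at least $\beta_jn/2$. If $f(R)$ denotes the number of images, this derivative equals
\[
\sum_{v\in V}\E\bigl[f(R\cup\{v\})-f(R\setminus\{v\})\bigr].
\]
The difference in brackets counts the pairs $(T,z')$, with $v\notin T$ and $z'$ defined on $R\setminus(T\cup\{v\})$, for which both extensions of $z'$ to $v$ give images. If $T\cup\{v\}\subset R$, then $(T\cup\{v\},z')$ is a $(j+1)$-cube on $R$. Each such cube arises in at most $j+1$ ways. Independence as above gives $(j+1)\E|\cQ_{j+1}(R)|\geq p_0^{j+1}\beta_jn/2$, proving the claim.

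Since $\beta_0=1$ and $\beta_{d+1}=0$, there is a least $e$ with $\lambda_e>0$. We have $e\geq k$ and $\lambda_{e-1}=0$. By diagonalisation, there are $V$ and $p\to0$ with $N_e(V,p)\geq\lambda_en/2$. Let $\cT\subset\cQ_e(V)$ be maximal such that any two members with the same set $T$ are at distance more than $p^{-1/2}$. Then (a) holds. Every $e$-cube is within distance $p^{-1/2}$ of a member of $\cT$ with the same set $T$, and the two have different images with probability at most $p^{1/2}$. Thus $N_e(V,p)\leq|\cT|+p^{1/2}d^en$, so $\cT$ is large.

For (b), fix $j$ and a constant $i$, and take a $p$-random set $R$ for a new constant $p$. Group the cubes $x\in\cT$ by the image of the $(e-1)$-cube $(S_j(x),z_x|_{V\setminus S_j(x)})$. Positions in one group agree on $R$. Turn every cube at distance more than $w$ from its representative in Lemma \ref{cells} into a singleton group. All groups now have diameter at most $2w$, and their expected number is at most
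\[
N_{e-1}(V,p)+\frac{2d^{e+1}n}{pw}.
\]
As $\lambda_{e-1}=0$, this is at most $n/i$ for suitable constants $p$ and $w$. Fix an outcome with as few groups as possible. For $i=1$ these groups form $\cP_j^1$. For $i>1$, pick one cube from each class of $\cP_j^{i-1}$, and merge the classes whose chosen cubes lie in the same group. This gives $\cP_j^i$, with diameters at most $2w_{i-1}+2w$.
\end{proof}

We fix $V$ and call the elements of $[e]$ \emph{directions}. In the next two subsections we replace $\cT$ by a large subfamily a constant number of times, restricting the partitions accordingly.

Let $B(x,w)$ be the set of columns within distance $w$ of $x$. A \emph{witness system} $W$ on a family of cubes assigns to each member $x$ a set $W(x)$ of boundedly many columns at bounded distance from $x$. The columns of $W(x)$ then agree with $z_x$ on all but boundedly many rows of $V$.

\subsection{Strings and light directions}
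Here we describe how neighbouring cubes look on each other's rows.

\begin{definition}
A \emph{$j$-string} of \emph{level} $i$ is a sequence $x_1,\ldots,x_K$ of distinct cubes in one class of $\cP_j^i$. It has \emph{type} $(\alpha,\gamma)$ if the entry of $z_{x_h}$ in row $v_j(x_g)$ is $\alpha$ whenever $h<g$, and $\gamma$ whenever $h>g$.

A property of $j$-strings \emph{persists} in a large family $\cS$ if the following holds. For every large $\cS'\subset\cS$ and every constant $K$, there is a constant $i$ such that $\cS'$ contains a large set of pairwise disjoint $j$-strings of length $K$ and level $i$ with that property.
\end{definition}

Persistence passes to large subfamilies. The trivial property persists by Proposition \ref{family}(b), since dividing each class into strings of length $K$ leaves at most $Kn/i$ cubes unused. Levels of strings will always be constants, so the rows $v_j(x_g)$ along a $j$-string are distinct by Proposition \ref{family}(a).

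\begin{lemma}\label{persist}
Suppose that a property $P$ persists in $\cS$, and that $P_1,\ldots,P_t$ are properties inherited by subsequences, where $t$ is a constant. Suppose that for every constant $K$ there is a constant $K'$ such that each string of length $K'$ with $P$ has a subsequence of length $K$ with some $P_h$. Then some $P_h$ persists in a large subfamily of $\cS$.
\end{lemma}
\begin{proof}
If not, we find in turn large families $\cS\supset\cS_1\supset\cdots\supset\cS_t$ and constants $K_h$ such that, at no constant level, $\cS_h$ contains a large set of disjoint strings of length $K_h$ with $P_h$. Take $K=\max_hK_h$. Then $\cS_t$ contains a large set of disjoint strings of length $K'$ with $P$. A large set of these yield the same $P_h$, a contradiction.
\end{proof}

A $j$-string is \emph{clean} for a witness system $W$ if, for all distinct members $x,x'$, every column of $W(x')$ agrees with $z_{x'}$ in row $v_j(x)$.

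\begin{lemma}\label{clean}
For every witness system $W$ there is a constant $M$ such that each string of length $(2M+1)K$ in its domain has a clean subsequence of length $K$.
\end{lemma}
\begin{proof}
Draw an arc from $x'$ to $x$ when the condition fails. Since the rows $v_j(x)$ are distinct, all out-degrees are at most a constant $M$ depending only on $W$. The underlying graph is $2M$-degenerate, and hence $(2M+1)$-colourable. Take a largest colour class.
\end{proof}

Consider the directions $j$ in turn. Suppose there is a constant $w$ such that
\begin{equation}\label{eq:heavy}
\kappa^+(B(x,w),S_j(x))>4\ell
\end{equation}
for a large set of $x\in\cT$. Then we replace $\cT$ by this set and call $j$ \emph{heavy}. Otherwise we call $j$ \emph{light}. In that case diagonalisation gives $\omega\to\infty$ such that $\kappa^+(B(x,\omega),S_j(x))\leq4\ell$ for almost all $x\in\cT$, and we delete the exceptions.

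For light $j$, choose $i^*\to\infty$ with $w_{i^*}\leq\omega/2$. In each class of $\cP_j^{i^*}$, pick a cube $x_0$ and take the cuts that Lemma \ref{cuts} gives for $\kappa^+(B(x_0,\omega),S_j(x_0))$. Denote this set of cuts by $\Pi_j(x)$ for every $x$ in the class. The construction gives the following.

\begin{lemma}\label{light}
If $j$ is light, then $|\Pi_j(x)|\leq4\ell$, and $\Pi_j$ is constant along $j$-strings of any constant level. For every constant $w$ and every segment $G$ of $\Pi_j(x)$, the set $B(x,w)\cap G$ does not shatter $T(x)$.
\end{lemma}

By Ramsey's theorem and Lemma \ref{persist}, we may shrink $\cT$ so that, for each light $j$, some type of $j$-strings persists. Fix one such type. If it is $(\eps,\eps)$, we call $j$ \emph{one-sided} and put $\eps_j=\eps$. Otherwise the type $(0,1)$ persists, by reversing strings if necessary. We then call $j$ \emph{two-sided} and put $\eps_j=1$.

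\subsection{Heavy directions}
A heavy direction may need many cuts near a single cube. Lemma \ref{classes} shows that it needs few in total.

\begin{lemma}\label{heavy}
Let $\cS\subset\cT$ be large, with a witness system $W$. There are a set $R\subset V$ and a large family $\cS'\subset\cS$ such that the following hold on $\cS'$, where $X(x)$ is the set of columns agreeing with $z_x$ on $R$.
\begin{enumerate}[(a)]
\item We have $W(x)\subset X(x)$, and cubes with the same set $X(x)$ are at bounded distance.
\item Let $j$ be heavy, and call cubes \emph{$j$-equivalent} if they have the same sets $S_j(x)$ and $X(x)$. There are sets of cuts $\Pi_j(x)$, depending only on the equivalence class of $x$, such that $X(x)\cap G$ shatters $T(x)$ for no segment $G$ of $\Pi_j(x)$. The number of pairs consisting of a class and one of its segments is $O(m^k)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each heavy direction, add to $W(x)$ boundedly many columns certifying (\ref{eq:heavy}). Let $U(x)$ consist of $T(x)$ and the rows of $V$ in which some column of $W(x)$ differs from $z_x$. Take a constant $M$ with $|U(x)|\leq M$ for all $x$, and apply Lemma \ref{cells} with $p=1/(4M)$ and $w=8d/p$. For some $R$, at least half of the cubes $x\in\cS$ have $R\cap U(x)=\emptyset$ and lie within distance $w$ of their representative. These form $\cS'$, and (a) follows.

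If $j$ is heavy, then $\kappa^+(X(x),S_j(x))>4\ell$ for all $x\in\cS'$. This forces $e=k$, since otherwise $S_j(x)$ contains a $k$-set and $\kappa^+(A,S_j(x))\leq\ell$. Choose $\Pi_j(x)$ by applying Lemma \ref{cuts} to $\kappa^+(X(x),S_j(x))$. By Lemma \ref{classes}, the number of pairs in (b) is at most $2\ell m\binom m{k-1}$.
\end{proof}

Apply Lemma \ref{heavy} once to $\cT$ with the empty witness system, and replace $\cT$ by the resulting family. For heavy $j$, call the resulting $j$-equivalence classes \emph{base classes}. In each of them, choose the position of one member as its \emph{centre}. Shrink $\cT$ so that the centre of the base class of $x$ has the same entry $\eps_j$ in row $v_j(x)$ for all $x\in\cT$. Heavy directions also count as \emph{one-sided}. The family $\cT$ is now fixed.

\begin{lemma}\label{heavymove}
In Lemma \ref{heavy} we may require the following as well.
\begin{enumerate}[(a),start=3]
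\item Let $j$ be heavy, let $\cS''\subset\cS'$ have a witness system $W'$, and let $s,t$ be functions from $\cS''$ to the columns. Then almost all $x\in\cS''$ are $j$-equivalent to some $x'\in\cS''$ such that $s(x')\geq s(x)$, the columns $t(x),t(x')$ lie in the same segment of $\Pi_j(x)$, and every column of $W'(x')$ has entry $\eps_j$ in row $v_j(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Before applying Lemma \ref{heavy}, add to $W(x)$, for each heavy $j$, a column that restricts to the centre of the base class of $x$. By (a), each base class then meets at most one of the new $j$-equivalence classes.

For each new class, let $z^*$ be the position of one of its members. It differs in boundedly many rows from the centre of any base class meeting this class. There are $O(m^k)$ base classes, and the rows $v_j(x)$ are distinct within each of them by Proposition \ref{family}(a). So almost all $x\in\cS'$ satisfy $z^*(v_j(x))=\eps_j$.

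Now group the cubes $x\in\cS''$ by their new class and the segment containing $t(x)$. There are $O(m^k)$ groups. In each group choose $x'$ maximising $s$. The columns of $W'(x')$ agree with $z^*$ on all but boundedly many rows of $V$, and the rows $v_j(x)$ in the group are distinct. Hence $x'$ works for all but boundedly many members of the group that satisfy $z^*(v_j(x))=\eps_j$.
\end{proof}

\subsection{Recurrent sets}
We next set aside a maximal set of directions whose rows are shattered arbitrarily often, and show that this leaves at most one two-sided direction.

For $H\subset[e]$, put $T_H(x)=\{v_j(x)\colon j\in H\}$. Let $B_H(x,w)$ consist of the columns of $B(x,w)$ that have entry $1-\eps_j$ in row $v_j(x)$ for every one-sided $j\notin H$.

\begin{definition}
A set $H\subset[e]$ is \emph{recurrent} if, for every constant $L$, there is a constant $w$ such that $\kappa(B_H(x,w),T_H(x))\geq L$ for a large set of $x\in\cT$.
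\end{definition}

The empty set is recurrent, because $x$ is a cube and so $B_\emptyset(x,e)\neq\emptyset$. Fix a maximal recurrent set $H$. Tameness gives $|H|<k$, so $H\neq[e]$. By maximality, there is a positive integer constant $L_0$ such that, for every $j\notin H$ and every constant $w$,
\begin{equation}\label{eq:maximal}
\kappa\bigl(B_{H\cup\{j\}}(x,w),T_{H\cup\{j\}}(x)\bigr)<L_0\qquad\text{for almost all }x\in\cT.
\end{equation}

\begin{lemma}\label{twosided}
At most one direction outside $H$ is two-sided.
\end{lemma}
\begin{proof}
Suppose that $j,j'\notin H$ are distinct and two-sided. Then $B_H=B_{H\cup\{j\}}=B_{H\cup\{j'\}}$. An \emph{$(a,L)$-alternation} in direction $j$ consists of a large family, witness systems $W^0,W^1$ on it, and $a$ successive intervals for each member $x$, such that for both $\eps\in\{0,1\}$:
\begin{itemize}
\item $W^\eps(x)\subset B_H(x,w)$ for a constant $w$, and its columns have entry $\eps$ in row $v_j(x)$;
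\item $\kappa(W^\eps(x)\cap I,T_H(x))\geq L$ for each of the $a$ intervals $I$.
\end{itemize}
We prove by induction on $a$ that $(a,L)$-alternations exist in both directions $j$ and $j'$ for all constants $L\geq1$. An $(L_0,1)$-alternation contradicts (\ref{eq:maximal}).

For $a=1$, recurrence gives a large family with a witness system $W(x)\subset B_H(x,w)$ such that $\kappa(W(x),T_H(x))\geq L$. By persistence and Lemma \ref{clean}, it contains a large set of disjoint clean $j$-strings $x^-,x,x^+$ of type $(0,1)$. For their middle members, put $W^0(x)=W(x^-)$ and $W^1(x)=W(x^+)$, and use the interval of all columns. The same argument works for $j'$.

For the induction step, take an $(a,L_0L)$-alternation in direction $j'$, and put $W=W^0\cup W^1$. Its family contains a large set of disjoint clean $j$-strings of type $(0,1)$ and length $3\cdot2^{L_0}$. Consider one of them, and let $Y$ be the union of the sets $W(x)$ along it. The members of the string share all their rows except $v_j$. Hence they share $T_{H\cup\{j'\}}$, and $Y\subset B_H(x,w')$ for every member $x$ and a constant $w'$. By (\ref{eq:maximal}) and Lemma \ref{cuts}, for almost all strings there are fewer than $L_0$ cuts such that $Y$ shatters $T_{H\cup\{j'\}}$ in no segment.

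For a member $x$ of such a string, call a segment $G$ \emph{rich} if $\kappa(W(x)\cap G,T_H(x))\geq L$. Let $I$ be one of the $a$ intervals of $x$, and let $\eps\in\{0,1\}$. There are $L_0L$ successive intervals in which $W^\eps(x)\cap I$ shatters $T_H(x)$. More than $L_0(L-1)$ of them contain no cut, so some segment contains $L$ of them. That segment is rich and meets $I$. The segments obtained for $\eps=0$ and $\eps=1$ are different, since otherwise $Y$ would shatter $T_{H\cup\{j'\}}$ there. Thus each of the $a$ successive intervals meets two rich segments, and $x$ has at least $a+1$ rich segments.

There are at most $2^{L_0}$ sets of segments, so three members $x^-,x,x^+$, in this order, have the same rich segments. Give $x$ the new witnesses $W(x^-)$ and $W(x^+)$, and use $a+1$ rich segments as its intervals. Doing this for each string gives an $(a+1,L)$-alternation in direction $j$. Exchanging $j$ and $j'$ completes the induction.
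\end{proof}

From now on, let $L=e(4\ell+2L_0)+1$. Lemma \ref{twosided} allows us to make all the remaining moves from left to right.

\begin{lemma}\label{start}
After possibly reversing the order of the columns, there are a large family $\cS\subset\cT$, witness systems $W_1,\ldots,W_L$ on $\cS$, and successive intervals $I_q(x)=[s_q(x),t_q(x)]$, $q\in[L]$, with the following properties.
\begin{enumerate}[(a)]
\item The set $W_q(x)$ lies in $I_q(x)$ and shatters $T_H(x)$. Its columns have entry $1-\eps_j$ in row $v_j(x)$ for every $j\notin H$.
\item For each light $j\notin H$ and each $q$, the following property of $j$-strings persists in $\cS$: whenever $x$ precedes $x'$, we have $s_q(x)\leq s_q(x')$ and $z_{x'}(v_j(x))=\eps_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Recurrence gives a large family with $2L+1$ intervals and witness systems satisfying (a), except for the entry in a two-sided direction. By enlarging the intervals, we may write them as $[b_{q-1}(x),b_q(x)]$ for $q\in[2L+1]$. For a light one-sided direction, (b) holds for any function $s_q$, because strings of type $(\eps_j,\eps_j)$ can be reordered freely. If no direction outside $H$ is two-sided, we keep any $L$ of the intervals.

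Otherwise, let $j$ be the unique two-sided direction outside $H$. Take a large set of disjoint $j$-strings $x^-,x$ of type $(0,1)$ that are clean for the union of the witness systems. Keep only their second members, and give $x$ the intervals and witnesses of $x^-$. These witnesses have entry $0=1-\eps_j$ in row $v_j(x)$, so (a) holds.

For $q=1,\ldots,2L$ in turn, apply the Erd\H{o}s--Szekeres theorem on monotone subsequences and Lemma \ref{persist}. We obtain a large subfamily in which, for each $q$, either the strings of type $(0,1)$ with $b_q$ non-decreasing persist, or those with $b_q$ non-increasing do. If the first case occurs for $L$ values of $q$, keep the intervals $[b_q,b_{q+1}]$ for these values. Otherwise keep $[b_{q-1},b_q]$ for $L$ values in the second case, and reverse the order of the columns. All earlier definitions and lemmas are symmetric under this reversal.
\end{proof}

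\begin{lemma}\label{fewcut}
Apply Lemmas \ref{heavy} and \ref{heavymove} to a large subfamily of $\cS$ with any witness system, obtaining $\cS'$. For almost all $x\in\cS'$, there is some $q\in[L]$ such that $I_q(x)$ contains no cut of any $\Pi_j(x)$ with $j\notin H$.
\end{lemma}
\begin{proof}
A light direction has cuts in at most $4\ell$ of the intervals. By the choice of $L$, it suffices to show that each heavy $j\notin H$ has cuts in fewer than $2L_0$ of them, for almost all $x$.

For each $q\in[L]$ and $\sigma\in\{0,1\}^H$, choose a column $y_{q,\sigma}(x)\in W_q(x)$ with pattern $\sigma$ on $T_H(x)$. Apply Lemma \ref{heavymove} with $W'=W_q$ and $s=t=y_{q,\sigma}$. For almost all $x$, we obtain a column $y_{q,\sigma}(x')$ at bounded distance from $x$ that lies in the same segment of $\Pi_j(x)$ as $y_{q,\sigma}(x)$. On $T(x)$, these two columns differ exactly in row $v_j(x)$.

Let $I_q'(x)$ be the union of the segments of $\Pi_j(x)$ that meet $I_q(x)$. It follows that, for a constant $w$ and almost all $x$, the set $B_{H\cup\{j\}}(x,w)\cap I'_q(x)$ shatters $T_{H\cup\{j\}}(x)$ for every $q$. If $2L_0$ of the intervals $I_q(x)$ contain a cut, then taking every second one gives $L_0$ disjoint intervals $I_q'(x)$. By (\ref{eq:maximal}), this happens only for a negligible set of $x$.
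\end{proof}

\subsection{Shattering a cube inside one segment}
We add the directions outside $H$ to the shattered set one at a time. A move in a given direction can be kept from passing the next cut in that direction, so we add first the direction whose next cut comes earliest.

\begin{definition}
Let $q\in[L]$ and $j\notin H$. Let $\theta$ be a function from a large subfamily of $\cS$ to the columns, with $\theta\geq t_q$. We call $\theta$ a \emph{$(q,j)$-deadline} if the following holds for every large subfamily $\cS''$ of its domain and every witness system $W$ on $\cS''$. A large set of cubes $x\in\cS''$ have a \emph{partner} $x'\in\cS''$ at bounded distance such that
\[
S_j(x')=S_j(x),\qquad\theta(x')=\theta(x),\qquad s_q(x')\geq s_q(x),
\]
and every column of $W(x')$ has entry $\eps_j$ in row $v_j(x)$.
\end{definition}

A deadline remains a deadline on any large subfamily. Whenever cuts $\Pi_j(x)$ are defined, let $\theta_{q,j}(x)$ be the last column of the segment containing $t_q(x)$.

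If $j$ is light, then $\theta_{q,j}$ is a $(q,j)$-deadline on $\cS$. Indeed, in any large subfamily we can take a large set of disjoint clean strings of length $4\ell+2$ with the property in Lemma \ref{start}(b). By Lemma \ref{light}, each has two members with the same value of $\theta_{q,j}$, and the later one is a partner of the earlier one.

If $j$ is heavy and $\Pi_j$ comes from Lemmas \ref{heavy} and \ref{heavymove}, then $\theta_{q,j}$ is a $(q,j)$-deadline by property (c), applied with $s=s_q$ and $t=t_q$. In this case the partners also satisfy $X(x')=X(x)$.

\begin{definition}
Let $J\subset[e]\setminus H$. A \emph{$(q,J)$-system ending by $\theta$} is a witness system $W$ on a large subfamily of $\cS$ such that $W(x)$ lies in $[s_q(x),\theta(x)]$ and shatters $T_{H\cup J}(x)$, and its columns have entry $1-\eps_j$ in row $v_j(x)$ for every $j\notin H\cup J$.
\end{definition}

\begin{lemma}\label{extend}
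Let $W$ be a $(q,J)$-system ending by $\theta$, and let $J'\subset[e]\setminus(H\cup J)$ be non-empty. Suppose that for each $j\in J'$ there is a $(q,j)$-deadline $\theta_j\geq\theta$ on the domain of $W$. Then a large subfamily has a $(q,J\cup J')$-system ending by $\max_{j\in J'}\theta_j$. It is obtained by repeatedly adding to the witnesses of a cube those of a partner.
\end{lemma}
\begin{proof}
Pass to a large subfamily on which the values $\theta_j(x)$ come in the same order for all $x$. Adding the directions in non-decreasing order of these values reduces the lemma to the case $J'=\{j\}$.

For each $x$ with a partner $x'$, take $W(x)\cup W(x')$. This set lies in $[s_q(x),\theta_j(x)]$. The cubes $x,x'$ share all their rows except $v_j$. So both $W(x)$ and $W(x')$ shatter $T_{H\cup J}(x)$, and both have the required entries in the directions outside $H\cup J\cup\{j\}$. In row $v_j(x)$, the first set has entry $1-\eps_j$ and the second has entry $\eps_j$. Their union therefore shatters $T_{H\cup J\cup\{j\}}(x)$.
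\end{proof}

The cuts for a heavy direction depend on the witnesses already chosen. We therefore finish the proof in two stages.

\begin{proof}[Proof of Theorems \ref{tame} and \ref{main}]
Let $\Lambda_q(x)$ be the maximum of $t_q(x)$ and the values $\theta_{q,j}(x)$ over light $j\notin H$. Call a pair $(q,j)$ with $j\notin H$ \emph{early} on a large subfamily of $\cS$ if that subfamily has a $(q,j)$-deadline that is at most $\Lambda_q$. Pairs with $j$ light are always early, and early pairs remain early on large subfamilies.

Choose a large subfamily on which the set of early pairs is maximal, and let $J_q=\{j\colon(q,j)\text{ is early}\}$. Each $W_q$ is a $(q,\emptyset)$-system ending by $t_q$. Applying Lemma \ref{extend} in turn for each $q$ with $J_q\neq\emptyset$, we obtain one large family that has a $(q,J_q)$-system $W_q^*$ ending by $\Lambda_q$ for every $q\in[L]$.

Apply Lemmas \ref{heavy} and \ref{heavymove} to this family with the witness system $\bigcup_qW_q^*$. This defines $X(x)$, and it defines $\Pi_j(x)$ and $\theta_{q,j}(x)$ for heavy $j\notin H$. By Lemma \ref{fewcut}, we may fix $q$ and pass to a large subfamily on which $I_q(x)$ contains no cut of any $\Pi_j(x)$ with $j\notin H$.

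Every direction $j\notin H\cup J_q$ is heavy. It satisfies $\theta_{q,j}(x)>\Lambda_q(x)$ for almost all $x$, since otherwise $(q,j)$ would be early on a large subfamily, contrary to maximality. Delete the exceptions, and use Lemma \ref{extend} to add these directions, if there are any, to $W_q^*$. We have $W_q^*(x)\subset X(x)$, and all partners used in this stage satisfy $X(x')=X(x)$. Hence a large family has a witness system $W$ such that $W(x)$ shatters $T(x)$ and
\[
W(x)\subset X(x)\cap\Bigl[s_q(x),\max_{j\notin H}\theta_{q,j}(x)\Bigr].
\]

Take any $x$ in this family, and let $j$ attain the maximum. Since $I_q(x)$ contains no cut of $\Pi_j(x)$, the displayed interval lies in one segment of $\Pi_j(x)$. If $j$ is light, this contradicts Lemma \ref{light}. If $j$ is heavy, it contradicts Lemma \ref{heavy}(b). Thus Theorem \ref{tame} holds, and Theorem \ref{main} follows from Lemma \ref{avoidtame}.
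\end{proof}

\section{Multivalued bounds}\label{multisection}
We now return to $r$-matrices for arbitrary $r\geq2$.

\subsection{Proof of Theorem \ref{multi}}
The upper bound uses the decomposition by supports from \cite{DS,PSY}, and the lower bound uses a standard construction.

\begin{proof}[Proof of Theorem \ref{multi}]
Let $A$ be a simple $m$-rowed $r$-matrix with no submatrix $F$. Group its columns by the set $U$ of rows in which their entries are $0$ or $1$, and by their entries outside $U$. There are at most $(r-1)^m$ groups. Restricted to $U$, each group is a simple $(0,1)$-matrix with no submatrix $F$. By Theorem \ref{main}, it has $O(m^k)$ columns.

For the lower bound, take the $\binom mk(r-1)^{m-k}$ columns with exactly $k$ zeros, placing columns with the same set of zeros consecutively. On any $k$ rows, the zero columns form an interval, so no non-zero column lies between two of them.
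\end{proof}

\subsection{Proof of Theorem \ref{explicit}}
This proof is independent of Section \ref{proofmain}. It starts from the polynomial proof of Theorem \ref{sauer}; see \cite{Smolensky}.

Consider the monomials $\prod_{i\in[m]}y_i^{a_i}$ with $0\leq a_i\leq r-1$, and call $\{i\colon a_i=r-1\}$ the \emph{top} of such a monomial. Exactly $D$ monomials have a top of size less than $k$. For a set $Z$ of columns, let $P(Z)\subset\mathbb R^Z$ be their span as functions on $Z$, and put $\rho(Z)=\dim P(Z)$.

If $Z$ misses the pattern $\sigma$ on a $k$-set $S$, then $\prod_{i\in S}\prod_{b\neq\sigma_i}(y_i-b)$ vanishes on $Z$, where $b$ ranges over the alphabet. So a monomial whose top contains $S$ agrees on $Z$ with a linear combination of monomials obtained by lowering some of its exponents in $S$. If its top equals $S$, it therefore lies in $P(Z)$. If $Z$ shatters no $k$-set, induction on the degree gives $P(Z)=\mathbb R^Z$.

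\begin{lemma}\label{rank}
If $Z_1,Z_2$ are disjoint sets of columns and $Z=Z_1\cup Z_2$ shatters at most $s$ sets of $k$ rows, then $\rho(Z)\geq\rho(Z_1)+\rho(Z_2)-2kus$.
\end{lemma}
\begin{proof}
Passing to subsets of the same rank, we may assume that $\rho(Z_1)=|Z_1|$ and $\rho(Z_2)=|Z_2|$. Write $P=P(Z)$. For a nowhere-zero function $g$ on $Z$, put $\delta(g)=\dim(P+gP)-\dim P$. Comparing $P$, $gP$ and $gg'P$ shows that $\delta(gg')\leq\delta(g)+\delta(g')$.

Suppose that $g$ depends only on $y_i$. Multiplying a monomial by $g$ gives a combination of monomials that differ from it only in the exponent of $y_i$. Hence $P+gP$ lies in the span of $P$ and the monomials whose top is a shattered $k$-set containing $i$. Each $k$-set is the top of $u$ monomials, so $\delta(g)\leq us_i$, where $s_i$ is the number of shattered $k$-sets containing $i$.

The function $h(y)=\sum_ir^iy_i$ is injective on $Z$. For $\tau>0$, the function $\tau^h$ is a product of one function of each coordinate. Therefore $\delta(\tau^h)\leq u\sum_is_i\leq kus$.

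Gaussian elimination gives a set $Y\subset Z$ and a basis $(f_y)_{y\in Y}$ of $P$ such that $f_y(y)=1$, and $f_y(y')=0$ whenever $h(y')>h(y)$. As $\tau\to\infty$, the function $\tau^{h-h(y)}f_y\in\tau^hP$ tends to the indicator function of $y$. Rank cannot increase in the limit, so $\dim(P+\mathbb R^Y)\leq|Y|+kus$. Equivalently, $\rho(Z\setminus Y)\leq kus$. As $Z_1$ and $Z_2$ have full rank, each has at most $kus$ elements outside $Y$. Hence $|Z_1|+|Z_2|-\rho(Z)=|Z\setminus Y|\leq2kus$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{explicit}]
Let $A$ be simple with no submatrix $F$, and put $N=\sum_{|S|=k}\kappa(A,S)$. By Lemma \ref{avoidtame}, $N\leq2(c-1)\binom mk$. By Lemma \ref{cuts}, the columns split into at most $N+1$ segments, none of which shatters a $k$-set.

For $i\geq0$, combine the segments from left to right into groups of $2^i$, allowing a shorter last group. Let $\rho_i$ be the sum of $\rho$ over these groups, so that $\rho_0=|A|$. For a fixed $i$, each $k$-set $S$ is shattered by at most $\kappa(A,S)$ groups. Lemma \ref{rank} therefore gives $\rho_{i-1}-\rho_i\leq2kuN$ for $i\geq1$. For $i=\lceil\log_2(D/u)\rceil$, we have $\rho_i\leq D(N/2^i+1)\leq Nu+D$. Thus $|A|\leq D+Nu(1+2ki)$.
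\end{proof}

\section{Further results and open questions}\label{closing}
Theorem \ref{tame} can be restated in terms of choices like those of \cite{PSY}. Let a \emph{$k$-choice} prescribe one forbidden $(0,1)$-pattern on each $k$-subset of $[m]$, and call a $(0,1)$-column \emph{valid} for it if the column shows none of these patterns. A single choice has $O(m^{k-1})$ valid columns by Theorem \ref{sauer}. Now take any sequence of $k$-choices in which the pattern on each $k$-set changes at most $\ell$ times. Then only $O_{k,\ell}(m^k)$ columns are valid for at least one member of the sequence, since ordering them by the first such member gives a $(k,\ell)$-tame matrix.

We do not know how $C_F$ grows with the number of columns of $F$. Nor do we know whether the logarithm in Theorem \ref{explicit} is needed when $F$ uses three or more symbols. A positive answer to the following question would settle both points.

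\begin{question}
For fixed $k$ and $r$, is $\fs(m,r,F)=O(c\,m^k(r-1)^m)$ uniformly over all $c$ and all $k\times c$ $r$-matrices $F$?
\end{question}

It also remains to characterise the $k$-rowed $(0,1)$-matrices $F$ for which $\fs(m,F)=o(m^k)$.

\end{document}
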